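\documentclass{amsart}

\usepackage{amsfonts,amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\def\H{{\bf H}}
\def\R{{\bf R}}
\def\I{\mathcal{I}}
\def\J{\mathcal{J}}
\def\C{\mathcal{C}}

\begin{document}

\title{A characterization of earthquake measures}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine which measured laminations of a hyperbolic surface are
earthquake measures. The condition is the divergence of one explicit
integral at each ideal point, and it identifies the image of Thurston's
parametrization of circle homeomorphisms. Next we read off from a circle
homeomorphism the times at which its earthquake path is defined. This
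also decides when the boundary of its convex hull in anti-de Sitter space
is complete. Last, we find the exact growth condition which can replace
boundedness in Thurston's existence theorem.
\end{abstract}

\maketitle

\section{Introduction}

An earthquake cuts the hyperbolic plane $\H$ along the leaves of a
geodesic lamination and reassembles the pieces, shifted to the left with
respect to one another, into the whole of $\H$. The size of the shift is
a transverse measure, called the earthquake measure. Thurston \cite{Thu}
proved that the boundary values of earthquakes are precisely the
orientation preserving homeomorphisms of the circle
$\hat{\R}=\R\cup\{\infty\}$. The homeomorphism determines the measure,
and the measure determines the homeomorphism up to a M\"obius map. We
thus have an injection
$$
\mathcal{EM}:PSL_2(\R)\backslash Homeo_+(\hat{\R})\to ML(\H)
$$
into the space of measured laminations.

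This map is not onto. If the vertical geodesics over the negative
integers are given weight $1$, then the strips between them are rescaled
by the factors $e^{-n}$, and after reassembly a half-plane is left
uncovered. Thurston showed that nothing of the kind happens if the
lamination is {\it bounded}, that is, if arcs of length $1$ have
uniformly bounded measure. The bounded class is well understood. It
corresponds to the quasisymmetric maps (see \cite{GHL}, \cite{Hu},
\cite{EMM}, \cite{Sa1}, \cite{Sa2}), the asymptotically conformal
deformations in it were identified by \v Sari\'c \cite{Sa3}, and its
natural topology was found by Miyachi and \v Sari\'c \cite{MS}. To our
knowledge, the problem of describing the full image of $\mathcal{EM}$ has
remained open since \cite{Thu}. Our main result solves it (see Theorem
3.1).

Let $\mu$ be a measured lamination and let $\xi\in\hat{\R}$. Move $\xi$
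to $\infty$ by any element of $PSL_2(\R)$. Writing $A\times B$ for the
set of geodesics joining $A$ to $B$, put
$$
L(x)=\mu\big([-x,-1]\times[1,\infty]\big),\qquad
R(x)=\mu\big((-\infty,-1]\times[1,x]\big)
$$
for $x\geq1$, and
$$
\I_\xi(\mu)=\int_1^\infty\Big(e^{-L(x)}+\frac{e^{R(x)}}{x^2}\Big)dx .
$$

\vskip .2 cm

\noindent {\bf Theorem 1.} {\it A measured lamination $\mu$ on $\H$ is an
earthquake measure if and only if $\I_\xi(\mu)=\infty$ for every
$\xi\in\hat{\R}$.}

\vskip .2 cm

By lifting, the theorem applies to every hyperbolic surface. It has the
following geometric meaning (see Corollary 3.1). Suppose that a geodesic
ray ending at $\xi$ has infinite measure. Let $r$ be the distance at
which the accumulated measure reaches $m$, and let $\theta$ be the angle
between the ray and the half-leaf issuing to its right at that point. The
condition at $\xi$ then reads
$$
\int_0^\infty\tan\frac{\theta}{2}\,\cosh(m-r)\,dm=\infty .
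$$
It can fail only if the leaves become tangent to the ray while the
transverse measure keeps pace with the arc length.

The closest earlier result is due to \v Sari\'c \cite{Sa4}. He
characterized the shears on the Farey tessellation which give
homeomorphisms by the divergence of a series along each chain of edges;
see also Basmajian \cite{Ba} on nested sequences of geodesics. Our Lemmas
3.1 and 3.2 are a continuous form of this kind of criterion, and of the
Seidel--Stern test for continued fractions \cite{Kh}. The decisive
further step is Lemma 3.3. Because all leaves move in the same direction,
their mutual position can be eliminated from the criterion. Only the
distributions $L$ and $R$ of their left and right endpoints remain.

\vskip .2 cm

In \cite{Sa3} the Teichm\"uller space is contracted along the earthquake
paths $t\mapsto t\,\mathcal{EM}([h])$, $0\leq t\leq1$. If $h$ is only a
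homeomorphism, such a path is known to be able to leave the image of
$\mathcal{EM}$ (compare \cite{Sa2}, \cite{BB}). We determine exactly when
it does, in terms of $h$ alone (see Theorem 4.1). Measure arcs of
$\hat{\R}$ by their visual angle from $i$. Denote by $\Delta_+(\epsilon)$
and $\Delta_-(\epsilon)$ the lengths of the images under $h$ of the arcs
of length $\epsilon$ which leave $\xi$ counterclockwise and clockwise,
respectively. Put
$$
\J_\xi(h,t)=\int_0^1\Big(\frac{\Delta_+(\epsilon)^t}{\epsilon^{1-t}}
+\frac{\epsilon^{1-t}}{\Delta_-(\epsilon)^t}\Big)\frac{d\epsilon}{\epsilon}.
$$

\vskip .2 cm

\noindent {\bf Theorem 2.} {\it Let $h\in Homeo_+(\hat{\R})$ and $0<t<1$.
Then $t\,\mathcal{EM}([h])$ is an earthquake measure if and only if
$\J_\xi(h,t)=\infty$ for every $\xi\in\hat{\R}$.}

\vskip .2 cm

For example, if $h(x)=x$ for $x\leq0$ and $h(x)=x^2$ for $x\geq0$, then
the path from the identity to $h$ is interrupted exactly for
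$1/3<t<1/2$.

The case $t=1/2$ has a consequence in Lorentzian geometry. The graph of
$h$ is a curve at infinity of anti-de Sitter space, and its convex hull
is bounded by two pleated surfaces \cite{Me}. They are complete if $h$ is
quasisymmetric \cite{BDMS}, but not in general \cite{BB}. Theorem 2 gives
a necessary and sufficient condition for their completeness (see
Corollary 4.1).

The interruptions of an earthquake path can be very irregular. For
instance, they can occur at all positive rational times and at no others
(see Theorem 4.2).

\vskip .2 cm

\noindent {\bf Theorem 3.} {\it The sets of the form
$\{t\geq0: t\mu\text{ is an earthquake measure}\}$, where
$\mu\in ML(\H)$, are exactly the $G_\delta$ subsets of $[0,\infty)$ which
contain $0$.}

\vskip .2 cm

Our last result says how far Thurston's boundedness assumption can be
relaxed (see Theorems 5.1 and 5.2). Let $\|\mu\|_z$ be the supremum of
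the measures of the geodesic arcs of length $1$ with midpoint $z$, and
let $d$ be the hyperbolic distance.

\vskip .2 cm

\noindent {\bf Theorem 4.} {\it Let $\omega:[0,\infty)\to[0,\infty)$ be
nondecreasing. All measured laminations which satisfy
$\|\mu\|_z\leq\omega(d(i,z))$ for every $z\in\H$ are earthquake measures
if and only if
$$
\int_0^\infty e^{-\omega(r)/2}\,dr=\infty .
$$}

In the disk model, a bound $2\log\log(1/\delta)+C$ on the measures of
unit arcs at small Euclidean distance $\delta$ from the boundary is
therefore sufficient, and the factor $2$ cannot be increased.

\section{Preliminaries: Unbounded laminations}

We work in the upper half-plane, so that the counterclockwise direction
on $\hat{\R}$ is the increasing one. Half-planes of $\H$ are taken to be
closed.

\begin{definition}
A measured lamination is a Radon measure $\mu$ on the space of unoriented
geodesics of $\H$ whose support consists of pairwise disjoint geodesics,
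called leaves. The strata of $\mu$ are the leaves and the components of
the complement of their union. For a geodesic arc $I$, we write $\mu(I)$
for the measure of the set of leaves meeting $I$.
\end{definition}

\begin{definition}
An earthquake is a bijection $E:\H\to\H$ which agrees on each stratum $S$
of a geodesic lamination with an isometry $E|_S\in PSL_2(\R)$, subject to
the following condition. For any two strata, $(E|_S)^{-1}\circ E|_{S'}$
is the identity or a translation whose axis weakly separates $S$ from
$S'$ and which is directed to the left as seen from $S$.
\end{definition}

An earthquake extends to a homeomorphism $h$ of $\hat{\R}$, and $h$
agrees with $E|_S$ at the ideal points of $S$ \cite{Thu}. The ideal
points of the strata are dense in $\hat{\R}$. The definition therefore
gives two properties.

\begin{itemize}
\item[(E1)] If the boundary of a half-plane $H$ lies in a stratum $S$,
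then $E(H)=E|_S(H)$.
\item[(E2)] The map $(E|_S)^{-1}\circ h$ fixes the ideal points of $S$,
and on the complementary arcs it moves no point clockwise.
\end{itemize}

On a leaf which is an atom of the measure, $E$ may be given any value
between its limits from the two sides. We call such a change {\it
sliding}. It affects neither the measure, nor the image, nor $h$.

We recall how one attempts to build an earthquake from a measured
lamination $\mu$ (see \cite{Thu}, \cite{EM}, \cite{GHL}). Let
$\Pi=\{z\in\H:\mathrm{Re}\,z\geq0\}$. For a half-plane $H=A(\Pi)$, where
$A\in SL_2(\R)$, put
$$
X(H)=A\begin{pmatrix}1/2&0\\0&-1/2\end{pmatrix}A^{-1}.
$$
This matrix generates the unit speed translation along $\partial H$ to
the left, as seen from outside $H$. Fix a base point $o$ which is not on
an atom. For a leaf $g$ not containing $o$, let $H_g$ be the half-plane
bounded by $g$ which does not contain $o$. Given $z\in\H$, cut the
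segment $[o,z)$ into consecutive disjoint arcs $I_1,\dots,I_k$, choose a
leaf $g_j\not\ni o$ meeting each $I_j$ of positive measure, and form the
product
$$
\exp\big(\mu(I_1)X(H_{g_1})\big)\cdots\exp\big(\mu(I_k)X(H_{g_k})\big).
$$
As the mesh tends to zero, the products converge to an isometry which
depends only on the stratum of $z$. These isometries define a map
$E^\mu:\H\to\H$. We use two results from the above references. If $\mu$
is bounded, in particular if it has finite total mass, then $E^\mu$ is an
earthquake with measure $\mu$. Any earthquake with measure $\mu$ equals
$E^\mu$ up to sliding and post-composition with an isometry. A change of
the base point also alters $E^\mu$ only in these two ways.

Let $D_n$ be the open disk of radius $n$ about $o$, and let $\mu_n$ be
the restriction of $\mu$ to the leaves meeting $D_n$. It has finite mass,
and $E^\mu=E^{\mu_n}$ on the strata of $\mu$ which meet $D_n$. So $E^\mu$
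has all the properties of an earthquake except, possibly, surjectivity.
Hence {\it $\mu$ is an earthquake measure if and only if $E^\mu$ is
onto}. For a half-plane $H$ bounded by a leaf $g$ we write
$H'=E^\mu|_g(H)$. Property (E1) of the earthquakes $E^{\mu_n}$ gives
\begin{equation}\label{pre}
(E^\mu)^{-1}(H')=H .
\end{equation}

\begin{definition}
An end of $\mu$ is a decreasing sequence of half-planes $H_n$, bounded by
leaves, with empty intersection. Their arcs at infinity shrink to a point
$\xi$, the tip of the end. The end is torn if
$\bigcap_nH_n'\neq\emptyset$, and we then say that $\mu$ is torn at
$\xi$.
\end{definition}

\begin{lemma}\label{ends}
The complement of $E^\mu(\H)$ is the union of the sets $\bigcap_nH_n'$
over all ends. In particular $E^\mu(\H)$ is convex, and $\mu$ is an
earthquake measure if and only if it is not torn at any point.
\end{lemma}

\begin{proof}
The sets $\bigcap_nH'_n$ are omitted by (\ref{pre}). Conversely, let $w$
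be omitted and let $z_n=(E^{\mu_n})^{-1}(w)$. Since $E^\mu(z_n)\neq w$,
the segment $[o,z_n]$ meets a leaf of $\mu$ disjoint from $D_n$. Let
$g_n$ be the first such leaf and let $H_n=H_{g_n}$. The maps $E^\mu$ and
$E^{\mu_n}$ move $g_n$ by the same isometry, so
$w\in E^{\mu_n}(H_n)=H_n'$. The half-planes $H_n'$ contain $w$, they do
not contain $E^\mu(o)$, and their boundaries do not cross. Hence they are
totally ordered by inclusion, and by (\ref{pre}) so are the $H_n$. Since
$H_n\cap D_n=\emptyset$, a subsequence of $H_n$ is an end, and
$w\in\bigcap_nH_n'$.

It follows that $E^\mu(\H)$ is an intersection of increasing unions of
open half-planes, which is convex.
\end{proof}

We will use the products defining $E^\mu$ in differential form. A {\it
chain} is a family $\C$ of leaves such that the half-planes $H_g$,
$g\in\C$, are totally ordered by inclusion, and such that every leaf
separating two members of $\C$ belongs to $\C$. A {\it parametrization}
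of $\C$ is a decreasing family of half-planes $H(s)$, together with a
nondecreasing, locally absolutely continuous function $m(s)$, such that
$s\mapsto\partial H(s)$ carries $dm$ to $\mu|_\C$. We allow some of the
geodesics $\partial H(s)$ not to be leaves. Along $\C$, the above
products are the Riemann products of the linear equation
\begin{equation}\label{ode}
\dot P_s=\dot m(s)\,P_s\,X(H(s)).
\end{equation}
Thus (\ref{ode}) has a solution in $SL_2(\R)$ which, whenever
$\partial H(s)\in\C$, agrees up to sliding with the restriction of
$E^\mu$ to this leaf. In particular $H(s)'=P_s(H(s))$ for such $s$.

\section{The image of the earthquake measure map}

We begin by describing decreasing families of half-planes by matrices.

\begin{definition}
Let $p,q\geq0$ be locally integrable on $[0,\infty)$. A frame with rates
$(p,q)$ is a locally absolutely continuous path $G_s\in SL_2(\R)$ such
that
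$$
\dot G_s=G_s\begin{pmatrix}0&p(s)\\q(s)&0\end{pmatrix}.
$$
\end{definition}

\begin{lemma}\label{stern}
The half-planes $G_s(\Pi)$ of a frame decrease. Their intersection is
nonempty if and only if $\int_0^\infty(p+q)\,ds<\infty$.
\end{lemma}

\begin{proof}
For $s_0\leq s$ the matrix $G_{s_0}^{-1}G_s$ has nonnegative entries, so
it maps $\Pi$ into itself. If the integral is finite, then $G_s$
converges in $SL_2(\R)$ and the intersection is a half-plane.

Suppose that the integral is infinite, and normalize $G_0$ to be the
identity. The entries of $G_s$ are nondecreasing. The diagonal ones are
therefore at least $1$, and the other two are at least $\int_0^sp$ and
$\int_0^sq$. So the product of the lengths of the two columns tends to
infinity. The columns lie in the positive quadrant and have determinant
$1$, hence the angle between them tends to zero. This says that the arcs
$G_s([0,\infty])$ shrink to a point.
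\end{proof}

An earthquake acts on the rates of a frame by multiplication.

\begin{lemma}\label{rates}
Let $G$ be a frame with rates $(p,q)$, let $H(s)=G_s(\Pi)$, and let $P$
solve {\rm(\ref{ode})}. Then
$$
F_s=P_sG_s\begin{pmatrix}e^{-m(s)/2}&0\\0&e^{m(s)/2}\end{pmatrix}
$$
is a frame with rates $(e^mp,e^{-m}q)$, and $F_s(\Pi)=P_s(H(s))$.
Consequently $\bigcap_sP_s(H(s))\neq\emptyset$ if and only if
$\int_0^\infty(e^mp+e^{-m}q)\,ds<\infty$.
\end{lemma}

\begin{proof}
By (\ref{ode}) and the definition of $X$,
$$
(PG)^{-1}\frac{d}{ds}(PG)=
\begin{pmatrix}\dot m/2&p\\q&-\dot m/2\end{pmatrix}.
$$
The last factor of $F$ cancels the diagonal terms and multiplies the
other two by $e^m$ and $e^{-m}$. It also preserves $\Pi$. Now apply Lemma
\ref{stern} to $F$.
\end{proof}

Next we express the rates in terms of endpoints. Let $G_s\in SL_2(\R)$ be
a locally absolutely continuous path with $G_s(\infty)=-\alpha(s)$ and
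$G_s(0)=1/\beta(s)$, where $0<\alpha<\infty$ is nondecreasing and
$0\leq\beta<\infty$ is nonincreasing. Up to sign,
$$
G=\begin{pmatrix}\rho\alpha&\sigma\\-\rho&\sigma\beta\end{pmatrix},
\qquad\rho,\sigma>0,\qquad\rho\sigma(1+\alpha\beta)=1 .
$$
Computing $G^{-1}\dot G$, we find that $G$ is a frame with rates $(p,q)$
exactly when
\begin{equation}\label{frame}
\frac{\dot\rho}{\rho}=-\frac{\beta\dot\alpha}{1+\alpha\beta},\qquad
\frac{\dot\sigma}{\sigma}=\frac{\alpha|\dot\beta|}{1+\alpha\beta},\qquad
p=\sigma^2|\dot\beta|,\qquad q=\rho^2\dot\alpha .
\end{equation}
The first two equations keep $\rho\sigma(1+\alpha\beta)$ constant. So any
locally absolutely continuous $\alpha$ and $\beta$ as above come from a
frame.

The factors $\rho$ and $\sigma$ depend on the whole history of the path.
The next lemma removes them from the criterion.

\begin{lemma}\label{key}
Let $G$ be a frame as in {\rm(\ref{frame})} with $\beta\to0$. Let $m$ be
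nondecreasing and locally absolutely continuous with $m\to\infty$. Then
$$
\int(e^mp+e^{-m}q)\,ds<\infty\quad\text{if and only if}\quad
\int(\alpha e^{-m}+\beta e^m)\,dm<\infty .
$$
\end{lemma}

\begin{proof}
Put
$$
K=\int e^m\sigma^2|d\beta|+\int e^{-m}\rho^2d\alpha,\qquad
K_0=\int e^m|d\beta|+\int e^{-m}d\alpha .
$$
The first integral of the lemma is $K$. By Fubini's theorem, the second
one differs from $K_0$ by a finite constant. Note that $\rho$ is
nonincreasing, $\sigma$ is nondecreasing and $\sigma\leq1/\rho$. If
\begin{equation}\label{drift}
\int\beta\,d\alpha<\infty,
\end{equation}
then (\ref{frame}) shows that $\rho$ and $\sigma$ stay between two
positive constants, so that $K$ and $K_0$ are comparable. It is thus
enough to derive (\ref{drift}) from the finiteness of either one.

If $K_0<\infty$, then
$e^{m(s)}\beta(s)\leq\int_s^\infty e^m|d\beta|\leq K_0$, and
$\int\beta\,d\alpha\leq K_0^2$.

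Suppose that $K<\infty$. Since $e^m\sigma^2$ is nondecreasing,
\begin{equation}\label{tail}
(e^m\sigma^2\beta)(s)\leq\int_s^\infty e^m\sigma^2|d\beta|\to0 .
\end{equation}
Since $e^{-m}\rho^2$ is nonincreasing, $e^{-m}\rho^2\alpha$ exceeds its
initial value by at most $K$. Multiplying the two estimates, we get
$$
\frac{\alpha\beta}{(1+\alpha\beta)^2}=\rho^2\sigma^2\alpha\beta\to0 .
$$
By continuity, either $\alpha\beta>1$ for all large $s$, or
$\alpha\beta<1$ for all large $s$. In the first case (\ref{frame}) gives
$$
\frac{d}{ds}\log(\sigma^2\beta)=
\frac{|\dot\beta|}{\beta}\cdot\frac{\alpha\beta-1}{\alpha\beta+1}\geq0,
$$
which contradicts (\ref{tail}). So $\rho\sigma>1/2$ for large $s$. By
(\ref{tail}) we then have
$\beta\leq e^{-m}\sigma^{-2}\leq4e^{-m}\rho^2$ for large $s$, and
(\ref{drift}) follows from $K<\infty$.
\end{proof}

Let $\mu$ be a measured lamination, and take a base point with $|o|<1$.
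From now on $\C$ denotes the set of leaves in
$(-\infty,-1]\times[1,\infty]$. We write their endpoints as $-\alpha$ and
$1/\beta$, where $\alpha\geq1\geq\beta\geq0$. Since leaves do not cross,
$\C$ is a chain, and along it $\alpha$ is nondecreasing and $\beta$ is
nonincreasing. The function $\alpha-\beta$ is injective on $\C$ and has
compact sublevel sets. The quantile function of its distribution
parametrizes $\C$ {\it by mass}. That is, it gives a monotone family of
leaves with endpoints $-\alpha(m)$ and $1/\beta(m)$, for
$0\leq m<\mu(\C)$, which carries Lebesgue measure to $\mu|_\C$.

Suppose that $\mu(\C)=\infty$. Then $\alpha(m)\to\infty$ and
$\beta(m)\to0$, because $L(x)$ and $R(x)$ are finite. Moreover,
$$
e^{-L(x)}=\int_{\{\alpha(m)>x\}}e^{-m}dm,\qquad
e^{R(x)}=1+\int_{\{\beta(m)\geq1/x\}}e^{m}dm .
$$
Integration in $x$ gives
\begin{equation}\label{mass}
\I_\infty(\mu)=\int_0^\infty\big(\alpha(m)e^{-m}+\beta(m)e^m\big)\,dm .
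\end{equation}

\begin{theorem}\label{main}
A measured lamination $\mu$ is torn at $\xi$ if and only if
$\I_\xi(\mu)<\infty$. Hence $\mu$ is an earthquake measure if and only if
$\I_\xi(\mu)=\infty$ for all $\xi\in\hat{\R}$.
\end{theorem}

\begin{proof}
We may assume that $\xi=\infty$. Consider first an end whose half-planes
are eventually of the form $H_n=\{\mathrm{Re}\,z\geq b_n\}$. Normalize
$E^\mu$ to be the identity on the first of these vertical leaves. Then
$E^\mu|_{\partial H_n}$ is a limit of compositions of maps
$z\mapsto b+e^\delta(z-b)$ with $b\leq b_n$ and $\delta\geq0$. Each of
them maps $H_n$ into itself. So $H_n'\subset H_n$, and the end is not
torn.

The leaves of any other end with tip $\infty$ eventually belong to $\C$
and are cofinal in it. The relative motion of two leaves of $\C$ depends
only on $\mu|_\C$. If $\mu(\C)<\infty$, then $\mu|_\C$ is an earthquake
measure, so by (E1) the end is not torn. In this case $L$ is bounded and
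$\I_\infty(\mu)=\infty$, as required.

Assume that $\mu(\C)=\infty$. Then $\C$ does contain an end with tip
$\infty$. Fill in the jumps of the monotone curve
$m\mapsto(\alpha(m),\beta(m),m)$ by straight segments, and parametrize
the result by arc length. We obtain monotone Lipschitz functions
$\alpha(s)$, $\beta(s)$, $m(s)$ on $[0,\infty)$. Let $G$ be a frame
associated with them by (\ref{frame}). As $m$ is constant on the inserted
segments, $G_s(\Pi)$ and $m(s)$ parametrize $\C$. By Lemma \ref{rates},
the end is torn if and only if $\int(e^mp+e^{-m}q)\,ds<\infty$. By Lemma
\ref{key} and (\ref{mass}), this is equivalent to
$\I_\infty(\mu)<\infty$.

The second assertion follows from Lemma \ref{ends}.
\end{proof}

\begin{remark}
The theorem shows that the convergence of $\I_\xi(\mu)$ does not depend
on the isometry used to move $\xi$ to $\infty$. If $\mu$ is invariant
under a Fuchsian group and $E^\mu$ is onto, then it is an earthquake of
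the quotient surface \cite{Thu}. So the same criterion holds on every
hyperbolic surface.
\end{remark}

\begin{corollary}
A measured lamination on $\H$ is an earthquake measure if and only if the
following two conditions hold.
\begin{itemize}
\item[(a)] For every geodesic ray of infinite measure,
$$
\int_0^\infty\tan\frac{\theta(m)}{2}\,\cosh\big(m-r(m)\big)\,dm=\infty .
$$
Here $r(m)$ is the distance at which the measure accumulated along the
ray reaches $m$, and $\theta(m)\in(0,\pi)$ is the angle there between the
ray and the half-leaf issuing to its right.
\item[(b)] For every horocyclic ray which has its center on the right,
$\int_0^\infty e^{-n(x)}dx=\infty$. Here $n(x)$ is the measure of the
leaves which end at the center and meet the initial arc of length $x$.
\end{itemize}
\end{corollary}

\begin{proof}
Put the ray of (a) in the position $r\mapsto ie^r$. Apart from an initial
part of finite measure, the leaves crossing it are those of $\C$. They
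satisfy $\alpha=e^r\tan(\theta/2)$ and $\beta=e^{-r}\tan(\theta/2)$. By
(\ref{mass}), the integral in (a) converges if and only if
$\I_\infty(\mu)$ does.

Put the ray of (b) in the position $x\mapsto i-1-x$. If $n$ is bounded,
the integral in (b) diverges. Otherwise $\C$ contains vertical leaves, so
$R(x)$ and $L(x+1)-n(x)$ are bounded. Again the integral converges if and
only if $\I_\infty(\mu)$ does.

Finally, if $\I_\infty(\mu)<\infty$, then $\mu(\C)=\infty$. So either the
first ray has infinite measure, or $n$ is unbounded on the second.
\end{proof}

\section{Earthquake paths and anti-de Sitter convex hulls}

The convergence of $\J_\xi(h,t)$ is unaffected by smooth changes of
coordinate at $\xi$ and at $h(\xi)$, because $\Delta_\pm$ are monotone.
We may therefore assume that $\xi=\infty$ and that $h$ fixes $0$ and
$\infty$. With $\epsilon=1/x$, the condition $\J_\infty(h,t)<\infty$
becomes
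\begin{equation}\label{hcond}
\int_1^\infty\Big(|xh(-x)|^{-t}+\frac{|xh(x)|^t}{x^2}\Big)dx<\infty .
\end{equation}
Theorem 2 follows from Lemma \ref{ends} and the next statement.

\begin{theorem}\label{path}
Let $h\in Homeo_+(\hat{\R})$, let $\mu=\mathcal{EM}([h])$ and let
$0<t<1$. Then $t\mu$ is torn at $\xi$ if and only if
$\J_\xi(h,t)<\infty$.
\end{theorem}

\begin{proof}
Normalize as above, and post-compose $E^\mu$ with an isometry so that its
boundary map is $h$. Parametrize $\C$ by its $\mu$-mass and write
$$
b=1/\beta,\qquad\alpha'=|h(-\alpha)|,\qquad b'=h(b).
$$

Assume first that $t\mu$ is torn at $\infty$. By Theorem \ref{main} and
(\ref{mass}), we have $\mu(\C)=\infty$ and
\begin{equation}\label{source}
\int_0^\infty\Big(\alpha e^{-tm}+\frac{e^{tm}}{b}\Big)dm<\infty .
\end{equation}
All $b(m)$ are finite. Otherwise $\beta$ would vanish eventually, and
(\ref{source}) would give $\I_\infty(\mu)<\infty$, although $\mu$ is an
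earthquake measure.

Let $G$ be the frame from the proof of Theorem \ref{main}, with rates
$(p,q)$, and let $F$ be its image from Lemma \ref{rates}. The arcs
$F_s([0,\infty])$ decrease. Whenever $\partial G_s(\Pi)\in\C$, the arc
runs from $b'$ through $\infty$ to $-\alpha'$. The reflected path
$$
\tilde F_s=\begin{pmatrix}-1&0\\0&1\end{pmatrix}F_s
\begin{pmatrix}0&1\\1&0\end{pmatrix}
$$
is thus a frame of the form (\ref{frame}), with $b'$ and $1/\alpha'$ in
the roles of $\alpha$ and $\beta$ at these values of $s$. Its rates are
$(\tilde p,\tilde q)=(e^{-m}q,e^mp)$. By (\ref{source}) and Lemma
\ref{key},
$$
\int\big(e^{(1-t)m}\tilde p+e^{-(1-t)m}\tilde q\big)\,ds
=\int\big(e^{-tm}q+e^{tm}p\big)\,ds<\infty .
$$
A second application of Lemma \ref{key}, to $\tilde F$ and $(1-t)m$,
gives
\begin{equation}\label{target}
\int_0^\infty\Big(b'e^{-(1-t)m}+\frac{e^{(1-t)m}}{\alpha'}\Big)dm<\infty .
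\end{equation}
Let the subscript $k$ denote the value at $m=k$. Since $\alpha$, $b$,
$\alpha'$ and $b'$ are monotone, the integrals (\ref{source}) and
(\ref{target}) may be replaced by sums over the integers. We have
\begin{align*}
(1-t)\int_{\alpha_k}^{\alpha_{k+1}}|xh(-x)|^{-t}dx
&\leq\frac{\alpha_{k+1}^{1-t}}{(\alpha'_k)^t}
=\big(\alpha_{k+1}e^{-tk}\big)^{1-t}
\Big(\frac{e^{(1-t)k}}{\alpha'_k}\Big)^t,\\
(1-t)\int_{b_k}^{b_{k+1}}\frac{|xh(x)|^t}{x^2}\,dx
&\leq\frac{(b'_{k+1})^t}{b_k^{1-t}}
=\Big(\frac{e^{tk}}{b_k}\Big)^{1-t}\big(b'_{k+1}e^{-(1-t)k}\big)^t .
\end{align*}
The right sides are summable by H\"older's inequality, which proves
(\ref{hcond}).

\vskip .3 cm

Conversely, assume (\ref{hcond}). Then no increasing affine map $\gamma$
satisfies $\gamma\leq h$ on $\R$. Indeed, such a map would make the
integrand at least a constant multiple of $x^{-2t}+x^{2t-2}\geq2/x$ for
large $x$. By (E2), $\infty$ is not an ideal point of any stratum. So the
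imaginary axis crosses leaves at arbitrarily large heights. These leaves
shrink to $\infty$, since a limit geodesic would be a leaf ending there.
As they lie in the support of $\mu$, we get that $\mu(\C)>0$, and that
$\alpha(m)$ and $b(m)$ are finite and tend to infinity as $m\to\mu(\C)$.

Let $P_m$ be the solution of (\ref{ode}) for the parametrization by mass.
By (E2), $P_m^{-1}\circ h$ fixes $-\alpha$ and $b$ and moves no point
clockwise. In particular $P_m$ is not affine, and the point
$P_m^{-1}(\infty)=P_m^{-1}(h(\infty))$ lies in $(-\infty,-\alpha)$. So
$$
P_m(x)=y_0-\frac{c}{x+x_0},\qquad x_0>\alpha,\quad y_0>b',\quad c>0,
$$
where $x_0$, $y_0$ and $c$ depend on $m$. On the interval $\{h<y_0\}$,
which contains $-\alpha$ and $b$, the map $P_m^{-1}\circ h$ is finite and
increasing. There (E2) says that $P_m^{-1}(h(x))\geq x$, that is,
\begin{equation}\label{rect}
(x+x_0)\big(y_0-h(x)\big)\leq c,\qquad\text{with equality at }x=b .
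\end{equation}
Taking $x=0$, we see that $c\geq\alpha b'\to\infty$ as $m\to\mu(\C)$.

Define positive increasing functions $U(c)$ and $V(c)$ by
$$
U\,|h(-U)|=c,\qquad V\,h(V)=c .
$$
By Fubini's theorem, (\ref{hcond}) gives
\begin{equation}\label{UV}
\int_1^\infty\Big(\frac{U(c)}{c^t}+\frac{c^t}{V(c)}\Big)\frac{dc}{c}<\infty .
\end{equation}
Both terms in the parentheses tend to zero, since $U$ and $V$ are
monotone. Hence their product $U/V$ tends to zero and is integrable with
respect to $dc/c$.

We use (\ref{rect}) at three more points. The choice $x=-x_0/2$ gives
$x_0\leq2U(c)$. The choice $x=h^{-1}(y_0/2)$ gives $xh(x)\leq c$, so that
$y_0\leq2h(V(c))=2c/V(c)$. The equality at $b$ then gives
$b+x_0\geq c/y_0\geq V(c)/2$. For $m$ close to $\mu(\C)$ we conclude that
\begin{equation}\label{ab}
\alpha<x_0\leq2U(c),\qquad b\geq V(c)/4 .
\end{equation}

It remains to compare $c$ with $e^m$. The second row of $P_m$ is
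$\pm c^{-1/2}(1,x_0)$. The matrix $X$ in (\ref{ode}) has eigenvalue $1/2$
on $(-\alpha,1)^T$ and eigenvalue $-1/2$ on $(b,1)^T$. Its first column
is therefore $-(b-\alpha,2)^T/(2(b+\alpha))$. The lower left entry of
(\ref{ode}) now reads
$$
\frac{d\log c}{dm}=1+\frac{2(x_0-\alpha)}{b+\alpha}.
$$
Thus $dm\leq d\log c$, and (\ref{ab}) gives
$$
0\leq d(\log c-m)\leq16\,\frac{U(c)}{V(c)}\,\frac{dc}{c}.
$$
So $\log c-m$ stays bounded as $m\to\mu(\C)$. In particular
$\mu(\C)=\infty$. By (\ref{ab}), the tail of the integral (\ref{source})
is at most a constant multiple of (\ref{UV}). Hence
$\I_\infty(t\mu)<\infty$, and $t\mu$ is torn at $\infty$.
\end{proof}

\begin{remark}
If $\J_\xi(h,t)<\infty$, then both terms in its definition tend to zero,
and so does $\Delta_+/\Delta_-$. The earthquake path from the identity to
$h$ is therefore uninterrupted as soon as
$\limsup_{\epsilon\to0}\Delta_+(\epsilon)/\Delta_-(\epsilon)>0$ at every
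point. No uniformity in the point or in the scale is needed.
\end{remark}

The boundary at infinity of three-dimensional anti-de Sitter space is
$\hat{\R}\times\hat{\R}$. We use the following result of Mess \cite{Me}
and of Benedetti and Bonsante \cite{BB}. The two boundary components of
the convex hull of the graph of $h\in Homeo_+(\hat{\R})$ correspond to
the left and to the right earthquake extending $h$. Each is isometric to
the image of $\H$ under the earthquake map with one half of the
corresponding measure. For the left earthquake this image is the convex
set $E^{\mu/2}(\H)$, where $\mu=\mathcal{EM}([h])$.

\begin{corollary}
The boundary component of the convex hull of the graph of $h$ which
corresponds to the left earthquake is complete if and only if
$$
\int_0^1\Bigg(\sqrt{\frac{\Delta_+(\epsilon)}{\epsilon}}
+\sqrt{\frac{\epsilon}{\Delta_-(\epsilon)}}\Bigg)
\frac{d\epsilon}{\epsilon}=\infty
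$$
at every $\xi\in\hat{\R}$. For the other component, the same holds with
$\Delta_+$ and $\Delta_-$ exchanged.
\end{corollary}

\begin{proof}
The component is complete exactly when $E^{\mu/2}$ is onto, so the first
claim is Theorem 2 with $t=1/2$. The second follows by conjugating $h$
with a reflection.
\end{proof}

\begin{theorem}
A set $T\subset[0,\infty)$ is equal to
$T(\mu)=\{t\geq0:E^{t\mu}\text{ is onto}\}$ for some $\mu\in ML(\H)$ if
and only if it is a $G_\delta$ set containing $0$.
\end{theorem}

\begin{proof}
The image of $E^{t\mu}$ is convex, so it is all of $\H$ if and only if it
meets each set $B$ of a countable base. For fixed $z$, the point
$E^{t\mu}(z)$ depends continuously on $t$ by (\ref{ode}). Hence the set
of $t$ for which $E^{t\mu}(\H)$ meets $B$ is open, and $T(\mu)$ is a
$G_\delta$ set. It clearly contains $0$.

For the converse, we first realize the complement of a nonempty compact
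set $K\subset(0,\infty)$. Choose numbers
$\tau_1,\tau_2,\ldots\in(0,\infty)\setminus K$ which visit each open
subinterval of this set infinitely often. Choose $0=m_0<m_1<\cdots$ such
that $m_n\,\mathrm{dist}(\tau_n,K)\geq n$. For $k\in K$, put
$$
N_n(k)=\begin{pmatrix}1&e^{-\tau_nm_n}\\0&1\end{pmatrix}
\ \text{ if }k<\tau_n,\qquad
N_n(k)=\begin{pmatrix}1&0\\e^{\tau_nm_n}&1\end{pmatrix}
\ \text{ if }k>\tau_n .
$$
These two matrices map $[0,\infty]$ onto the two arcs into which
$e^{-\tau_nm_n}$ divides it. The half-planes
$H_n(k)=N_1(k)\cdots N_n(k)(\Pi)$, for $n\geq0$ and $k\in K$, thus have
disjoint or equal boundaries. They form a tree with root $\Pi$ in which
each vertex has one or two children. The points of $K$ leading to a given
vertex form a compact set, so each infinite branch comes from some
$k\in K$. Let $\mu_K$ give the weight $m_{n+1}-m_n$ to the boundary of
each half-plane of generation $n$.

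We parametrize the branch of $k$ by a frame as follows. For
$n=1,2,\dots$ in turn, first raise $m$ from $m_{n-1}$ to $m_n$ with the
frame fixed. Then, with $m$ fixed, multiply the frame on the right by the
unipotent path from the identity to $N_n(k)$. For this frame,
\begin{equation}\label{sum}
\int\big(e^{tm}p+e^{-tm}q\big)\,ds
=\sum_{\tau_n>k}e^{(t-\tau_n)m_n}+\sum_{\tau_n<k}e^{(\tau_n-t)m_n}.
\end{equation}
If $t=k$, the right side is at most $\sum_ne^{-n}$. If $t\geq0$ is not in
$K$, then infinitely many $\tau_n$ lie between $t$ and $k$. Each of them
contributes at least $1$, so (\ref{sum}) diverges for every $k$.

The case $t=0$ and Lemma \ref{stern} show that each branch has empty
intersection. By K\"onig's lemma, only finitely many of the half-planes
meet a given compact set. So $\mu_K$ is a measured lamination, and its
ends are given by the branches. By (\ref{sum}) and Lemmas \ref{ends} and
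\ref{rates}, we have $T(\mu_K)=[0,\infty)\setminus K$.

In general, $[0,\infty)\setminus T$ is a countable union of compact sets
$K_j\subset(0,\infty)$. Place isometric copies of the $\mu_{K_j}$ in a
locally finite family of disjoint half-planes, and let $\mu$ be their
sum. Each end of $\mu$ is eventually an end of one of the copies, so
$T(\mu)=T$.
\end{proof}

\section{Maximal rate of increase toward the boundary}

The sufficiency in Theorem 4 holds in a stronger form, in which the
growth is tested on each ray separately.

\begin{theorem}
Let $\mu$ be a measured lamination. Suppose that
$$
\int_0^\infty\exp\Big(-\frac12\|\mu\|_{z(r)}\Big)\,dr=\infty
$$
for every unit speed geodesic ray $z(r)$ issuing from $i$. Then $\mu$ is
an earthquake measure.
\end{theorem}

\begin{proof}
Given $\xi$, move it to $\infty$ by a rotation about $i$. Let $x\geq3$,
and consider the arc of length $1$ on the semicircle $|z|=x$ with
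midpoint $ix$. Its endpoints have real parts $\pm x\tanh\frac12$, and
$\tanh\frac12>\frac38$. The two sides of a leaf of $\C$ are distinguished
by the sign of
$$
\beta|z|^2-\alpha-(1-\alpha\beta)\,\mathrm{Re}\,z .
$$
If $\alpha\leq x/3$ and $\beta\leq1/(3x)$, then
$|\beta x^2-\alpha|\leq x/3$ and $1-\alpha\beta\geq8/9$. So the leaf
separates the endpoints of the arc. It follows that
$$
\|\mu\|_{ix}\geq L(x/3)-R(3x).
$$
By the inequality between the arithmetic and the geometric mean,
$$
\int_3^\infty e^{-\|\mu\|_{ix}/2}\,\frac{dx}{x}
\leq\frac12\int_3^\infty\Big(e^{-L(x/3)}+\frac{e^{R(3x)}}{x^2}\Big)dx
\leq\frac32\,\I_\infty(\mu).
$$
The left side is infinite by assumption, and Theorem \ref{main} applies.
\end{proof}

\begin{remark}
The hypothesis passes to smaller measures and to reflected laminations.
In particular, if $\|\mu\|_z=o(\log d(i,z))$, then both the left and the
right earthquake paths of $\mu$ are defined for all time.
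\end{remark}

\begin{theorem}
Let $\omega:[0,\infty)\to[0,\infty)$ be nondecreasing with
$\int_0^\infty e^{-\omega(r)/2}dr<\infty$. Then there is a measured
lamination $\mu$ which satisfies $\|\mu\|_z\leq\omega(d(i,z))$ for all
$z$ and which is not an earthquake measure.
\end{theorem}

\begin{proof}
Put $v(m)=\frac12\omega(\frac{m-1}{2})-1$, and choose $m_0\geq1$ with
$v(m_0)\geq0$. For $m\geq m_0$, let
$$
f(m)=e^{-(m-m_0)/2}+\frac12\int_{m_0}^me^{-(m-y)/2}e^{-v(y)}\,dy,
\qquad u=-\log f .
$$
The function $f$ is integrable, because $e^{-v}$ is. It is a weighted
average of $1$ and of earlier values of $e^{-v}$, so $f\geq e^{-v}$.
Also $\dot f=(e^{-v}-f)/2$ almost everywhere. Hence
$$
0\leq\dot u\leq\tfrac12,\qquad0\leq u(m)\leq\min\{v(m),m/2\}.
$$
Let $g_m$ be the geodesic with endpoints $-\alpha_m=-e^{m-u(m)}$ and
$b_m=e^{m+u(m)}$. These geodesics are disjoint and leave every compact
set. Let $\mu$ be the image of Lebesgue measure on $[m_0,\infty)$ under
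$m\mapsto g_m$. By (\ref{mass}),
$$
\I_\infty(\mu)=2\cosh m_0\int_{m_0}^\infty f(m)\,dm<\infty,
$$
so $\mu$ is not an earthquake measure.

Let $I$ be a closed arc of length $1$ with midpoint $z$ which meets some
leaf. The leaves meeting it are the $g_m$ with $m$ in an interval
$[j,k]$, and $\mu(I)=k-j$. If $k-j\geq2$, then $\alpha_k\geq2\alpha_j$
and $b_k\geq2b_j$. Since $\alpha_m\leq b_m$, the cross-ratio formula for
the distance between two geodesics gives
$$
\sinh^2\frac12\geq\sinh^2\frac{d(g_j,g_k)}{2}
=\frac{(\alpha_k-\alpha_j)(b_k-b_j)}{(\alpha_j+b_j)(\alpha_k+b_k)}
\geq\frac{\alpha_k}{16\,b_j}=\frac{e^{k-j-u(j)-u(k)}}{16}.
$$
As $16\sinh^2\frac12<e^2$, we obtain $k-j\leq2u(k)+2$. This also holds if
$k-j<2$.

Each point of $g_k$ has modulus at least $\alpha_k\geq e^{k/2}$, so its
distance from $i$ is at least $k/2$. Thus $d(i,z)\geq(k-1)/2$, and
$$
\mu(I)\leq2v(k)+2=\omega\Big(\frac{k-1}{2}\Big)\leq\omega(d(i,z)).
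$$
This completes the proof of the theorem, and of Theorem 4.
\end{proof}

\end{document}
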